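\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\wpow}[1]{{\textstyle\bigwedge}^{#1}}

\begin{document}

\title{Where the rows of a Veronese Betti table end}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
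Ein and Lazarsfeld have conjectured exactly which entries in the graded Betti table of the $d$-fold Veronese embedding of $\PP^n$ are non-zero. We prove that, in characteristic zero and for $d$ large, every row ends at precisely the predicted column. This holds in every dimension and for every fixed twist. The proof attaches a random point configuration to a hypothetical sequence of extra syzygies. Integral geometry then forces these syzygies to concentrate near a linear space, where they are shown to vanish by interpolation.
\end{abstract}

\small
\tableofcontents
\normalsize

\section{Introduction}

Let $S=\CC[x_0,\dots,x_n]$ and let $d\geq 1$ and $b\geq 0$ be integers. We regard $\bigoplus_m S_{md+b}$ as a graded module over the symmetric algebra of $S_d$. For $b=0$ it is the coordinate ring of the $d$-fold Veronese embedding of $\PP^n$. The entry in column $p$ and row $q$ of its Betti table is the dimension of the space $K_{p,q}(n,b;d)$, the homology of
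\[
\wpow{p+1}S_d\otimes S_{(q-1)d+b}\longrightarrow \wpow{p}S_d\otimes S_{qd+b}\longrightarrow \wpow{p-1}S_d\otimes S_{(q+1)d+b}.
\]
These dimensions are the same over all fields of characteristic $0$.

For $0\leq q\leq n$ and $d\geq b+q+1$ put
\begin{align*}
p_{\min}&=\binom{d+q}{q}-\binom{d-b-1}{q}-q,\\
p_{\max}&=\binom{d+n}{n}-\binom{d+n-q}{n-q}+\binom{n+b}{n-q}-q-1.
\end{align*}
By Ein and Lazarsfeld \cite{EL} and Ein, Erman and Lazarsfeld \cite{EEL}, one has $K_{p,q}(n,b;d)\neq 0$ whenever $p_{\min}\leq p\leq p_{\max}$. This is expected to be the whole truth; see \cite[\S7]{EL} and \cite[Conj.\,2.3]{ELsurvey}.

\begin{conjecture}[Ein, Lazarsfeld]\label{conj}
One has $K_{p,q}(n,b;d)=0$ for $p<p_{\min}$ and for $p>p_{\max}$.
\end{conjecture}

The conjecture is known for the Veronese surfaces (see \cite{Kemeny} for references), and for the rows $q=0$ and $q=n$ when $d\gg0$ \cite[Rem.\,6.5]{EL}. For the remaining rows, Park \cite{Park} proved vanishing for $p\leq Cd^{q-1}$ and for $p\geq\binom{d+n}{n}-Cd^{n-q}$, with some $C>0$. This gives the correct orders of magnitude. For $q=1$, $b=0$ and $n\geq 3$, Kemeny \cite{Kemeny} obtained vanishing for $p\geq \binom{d+n-1}{n}+\binom{d+n-2}{n-2}$, which exceeds $p_{\max}$ by a term of order $d^{n-2}$.

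We prove the conjectured upper bound in large degree, for all remaining rows and without error term.

\begin{theorem}\label{main}
Fix $n$, $b\geq 0$ and $1\leq q\leq n-1$. If $d$ is sufficiently large, then
\[
\max\{\,p \mid K_{p,q}(n,b;d)\neq 0\,\}=p_{\max}.
\]
\end{theorem}

\begin{example}
For $d\gg0$, the rows $q=1,2,3$ of the Betti table of the $d$-fold Veronese embedding of $\PP^4$ end in the columns
\[
\binom{d+3}{4}+2,\qquad \binom{d+4}{4}-\binom{d+2}{2}+3,\qquad \binom{d+4}{4}-d-1.
\]
\end{example}

\begin{remark}
We do not prove all of Conjecture~\ref{conj}. Our argument uses compactness and gives no explicit bound on $d$. It yields the vanishing for $p<p_{\min}$ when $d-b$ is fixed and $d\gg0$ (this is Theorem~\ref{dual}), but not when $b$ is fixed. In particular it does not address the conjecture of Ottaviani and Paoletti \cite{OP}, whose case $d=4$ was recently settled in \cite{fourth}.
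\end{remark}

In Section~\ref{sec:koszul} we dualize the problem, so that it concerns the $k$th cohomology of a vector bundle, where $k=n-q$. In Section~\ref{sec:gen} we show that this cohomology is spanned by explicit classes, each given by a tensor product of forms of degree $d$ and a \v{C}ech cocycle with poles of bounded order. In Section~\ref{sec:vanishing} we prove that such a class is zero if its factors involve mainly the variables $x_0,\dots,x_k$. This step produces the exact value of $p_{\max}$. It refines the evaluation at general points by which Green \cite{Green} proved his vanishing theorem.

The main difficulty is to reduce to this situation, since a syzygy need not be a decomposable tensor and has no evident geometric support. We do this in Sections~\ref{sec:limit} and~\ref{sec:plane}. A sequence of non-zero classes with $d\to\infty$ gives rise to a random configuration of points. We show that these points trace out a $k$-dimensional variety, and a volume count shows that the variety is linear. The proof is completed in Section~\ref{sec:conclusion}.

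\section{Koszul cohomology and \v{C}ech symbols}\label{sec:koszul}

\subsection{Duality}

Let $M$ be the kernel of the evaluation map $S_d\otimes\OO_{\PP^n}\to\OO_{\PP^n}(d)$. The Koszul differential $\delta$ gives exact sequences
\begin{equation}\label{ses}
0\longrightarrow\wpow{j+1}M\longrightarrow\wpow{j+1}S_d\otimes\OO\stackrel{\delta}{\longrightarrow}\wpow{j}M(d)\longrightarrow0,
\end{equation}
where twists are always taken after exterior powers. It follows that $K_{p,q}(n,b;d)\cong H^q(\PP^n,\wpow{p+q}M(b))$ for $1\leq q\leq n-1$. Put
\[
k=n-q,\qquad \beta=b+q,\qquad u=\binom{d+n}{n}-p-q,\qquad N(s)=\binom{s+k}{k}.
\]
Since $\det M=\OO(-d)$, Serre duality identifies the dual of $K_{p,q}(n,b;d)$ with
\[
H(u,d)=H^k\big(\PP^n,\wpow{u-1}M(d-\beta-k-1)\big).
\]
The inequality $p>p_{\max}$ becomes $u\leq N(d)-N(\beta)$. So Theorem~\ref{main} follows from the next statement, whose proof occupies the rest of the paper.

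\begin{theorem}\label{dual}
Fix $1\leq k\leq n-1$ and $\beta\geq0$. If $d$ is sufficiently large, then $H(u,d)=0$ for all $1\leq u\leq N(d)-N(\beta)$.
\end{theorem}

\subsection{Symbols}

For a vector bundle $\mathcal G$ on $\PP^n$, let $\HH(\mathcal G)$ be the direct limit of the spaces $H^k(U,\mathcal G)$, over all open $U$ whose complement has codimension at least $k+1$. Local cohomology along such a complement vanishes in degrees $\leq k$. Hence each $H^k(U,\mathcal G)$, and in particular $H^k(\PP^n,\mathcal G)$, is a subspace of $\HH(\mathcal G)$.

Let $F_0,\dots,F_k$ be a regular sequence of forms and let $\sigma$ be a global section of $\mathcal G(\sum\deg F_i)$. The \v{C}ech cocycle $\sigma/(F_0\cdots F_k)$ defines a class
\[
[\sigma;F_0,\dots,F_k]\in\HH(\mathcal G).
\]
This \emph{symbol} changes sign when two of the $F_i$ are interchanged. It is unchanged when $\sigma$ and one $F_i$ are multiplied by the same form, as long as the sequence stays regular. We use two further standard facts.
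\begin{itemize}
\item[(S1)] If $\sigma$ restricts to zero on the scheme $X=V(F_1,\dots,F_k)$, then the symbol is zero. Indeed $\sigma=\sum_{i\geq1} F_i\sigma_i$ on the affine open set $F_0\neq0$.
\item[(S2)] If $\sigma|_X=F_0\sigma'$, then up to sign the symbol is the image of $\sigma'$ under the composite of the $k$ connecting maps leading from $X$ to $\PP^n$.
\end{itemize}

Write $\mathbf A=\HH(\OO(-\beta-k-1))$. For $\theta=v_1\otimes\dots\otimes v_u\in S_d^{\otimes u}$ and $\eta\in\mathbf A$ we put
\[
\theta\cdot\eta=\delta(v_1\wedge\dots\wedge v_u)\,\eta\ \in\ \HH\big(\wpow{u-1}M(d-\beta-k-1)\big).
\]
The space on the right contains $H(u,d)$.

From now on $x$ stands for $x_0,\dots,x_k$, and the other variables are called $z_1,\dots,z_{n-k}$. Let $O=V(x_0,\dots,x_k)$. Projecting from $O$ we find that
\[
A:=H^k(\PP^n\setminus O,\OO(-\beta-k-1))=\bigoplus_{\gamma\in\mathbb N^{n-k}}z^\gamma\,\big(\CC[x]_{\beta+|\gamma|}\big)^\vee .
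\]
Let $A_{\leq J}$ be the sum of the terms with $|\gamma|\leq J$. For $y=(1:y_1:\dots:y_k)\in\PP^k$, let $\Lambda_y$ be the fibre over $y$, that is, the linear space $V(x_1-y_1x_0,\dots,x_k-y_kx_0)$. Put
\[
e_y=[1;x_0^{\beta+1},x_1-y_1x_0,\dots,x_k-y_kx_0],\qquad \zeta_l=z_l/x_0 .
\]
Then $\zeta^\gamma e_y$ is $z^\gamma$ times evaluation at $y$. So the $\gamma$-part of $A$ is spanned by the classes $\zeta^\gamma e_y$, for $y$ in any set of $N(\beta+|\gamma|)$ general points.

\subsection{An exchange relation}

Let $\eta=[h;F_0,\dots,F_k]\in\mathbf A$. Let $F,L$ be forms of the same degree such that $L,F_1,\dots,F_k$ is regular. For $f=F/L$ we write $f^j\eta=[hF^j;F_0L^j,F_1,\dots,F_k]$.

\begin{lemma}\label{exchange}
Let $I\subseteq\{1,\dots,u\}$. Let $v_i\in S_{d-\deg F}$ for $i\in I$, and let $v_i\in(F_1,\dots,F_k)_d$ for $i\notin I$. For $I'\subseteq I$, let $\theta_{I'}$ be obtained from $\bigotimes v_i$ by multiplying $v_i$ by $F$ if $i\in I'$, and by $L$ if $i\in I\setminus I'$. Then
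\[
\sum_{I'\subseteq I}(-1)^{|I'|}\,\theta_{I'}\cdot f^{|I\setminus I'|}\eta=0 .
\]
\end{lemma}

\begin{proof}
View tensors as polynomials in $u$ sets of variables $\mathbf y_1,\dots,\mathbf y_u$, and let $\mathbf y_0$ be the variables of $\PP^n$. After bringing the symbols to a common denominator, the numerator is $h$ times the result of applying $\delta$ to
\[
\prod_{i\in I}\big(F(\mathbf y_0)L(\mathbf y_i)-L(\mathbf y_0)F(\mathbf y_i)\big)\prod_{i=1}^u v_i(\mathbf y_i).
\]
The $i$th term of $\delta$ sets $\mathbf y_i=\mathbf y_0$. This term is zero if $i\in I$, and it vanishes on $V(F_1,\dots,F_k)$ otherwise. Now use (S1).
\end{proof}

\section{Explicit generators}\label{sec:gen}

\subsection{Reduction modulo powers of linear forms}

As in \cite{EEL} we work modulo powers of linear forms, but our exponents stay bounded as $d$ grows. This is made possible by Park's theorem \cite[Thm.\,1.2 and Prop.\,2.1]{Park}. For the bundle $M$ on $\PP^m$ it states that
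\begin{equation}\label{park}
H^{r+1}\big(\PP^m,\wpow{j+1}M(e)\big)=0\qquad\text{if $0\leq r<m$, $e\geq0$ and $j\leq ed^r/m!$.}
\end{equation}

\begin{proposition}\label{generators}
There are positive integers $t_0,\dots,t_k$ and $C$ such that the following holds for $d\gg0$ and $u\leq N(d)$. The space $H(u,d)$ is spanned by classes of the form
\begin{equation}\label{class}
\Big(\bigotimes_{r=0}^k\bigotimes_{i\in B_r}\ell_r^{t_r}w_i\Big)\cdot[h;\ell_0^{t_0},\dots,\ell_k^{t_k}],
\end{equation}
where $\ell_0,\dots,\ell_k$ are independent linear forms, $h$ and the $w_i$ are forms, and $\{1,\dots,u\}$ is partitioned into blocks $B_0,\dots,B_k$ with $|B_r|\leq Cd^r$.
\end{proposition}

\begin{proof}
We choose $t_r$ and $\ell_r$ for $r=k,k-1,\dots,0$ in turn. Put
\[
R_r=S/(\ell_{r+1}^{t_{r+1}},\dots,\ell_k^{t_k}),\qquad X_r=\operatorname{Proj}R_r,\qquad e_r=t_{r+1}+\dots+t_k-\beta-k-1 .
\]
Let $M_r$ be the kernel of $(R_r)_d\otimes\OO_{X_r}\to\OO_{X_r}(d)$, and let
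\[
H_r(j)=H^r\big(X_r,\wpow jM_r(d+e_r)\big).
\]
For $r=0$ we take this space modulo the image of $\delta$. Thus $H(u,d)=H_k(u-1)$. At stage $r$ we deal with the spaces $H_r(j)$ for $j\leq C_rd^r$, where $C_r$ is a constant provided by the previous stage.

Choose a complement $V$ of $\langle\ell_{r+1},\dots,\ell_k\rangle$ in $S_1$, and a non-zero $\ell=\ell_r\in V$. The support of $X_r$ is a linear space of dimension $n-k+r>r$. The sheaf $\OO_{X_r}$ is filtered by bounded twists of the structure sheaf of this linear space, on which $M_r$ restricts to the sum of the bundle $M$ and a trivial bundle. So by \eqref{park} there is a constant $t=t_r$ such that $H^{r+1}(X_r,\wpow{j+1}M_r(e_r+t))=0$ for all $j\leq C_rd^r$. Put $W=\ell^t(R_r)_{d-t}$.

If $r\geq1$, then \eqref{ses} gives $H^r(X_r,\wpow jM_r(d+e_r+t))=0$. Since $M_r|_{X_{r-1}}\cong (W\otimes\OO)\oplus M_{r-1}$, the connecting map is a surjection
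\begin{equation}\label{surj1}
\bigoplus_i\wpow{j-i}W\otimes D_i\longrightarrow H_r(j),\qquad D_i=H_{r-1}(i).
\end{equation}
For $r=1$ we use here that sections in the image of $\delta$ lift to $X_1$, so that they map to zero.

If $r=0$, then for every section $\sigma$ of $\wpow jM_0(d+e_0)$ we can write $\ell^t\sigma=\delta\tau$, and $\tau$ is a Koszul cycle modulo $\ell^t$. So $\tau\mapsto\delta\tau/\ell^t$ defines a surjection
\begin{equation}\label{surj0}
\bigoplus_i\wpow{j+1-i}W\otimes D_i\longrightarrow H_0(j),
\end{equation}
where now $D_i$ is the space of Koszul cycles in $\wpow i(R_{-1})_d\otimes(R_{-1})_{e_{-1}}$.

We claim that, for a suitable constant $C_{r-1}$, the images of the summands with $i\leq C_{r-1}d^{r-1}$ generate $H_r(j)$ as a representation of $\GL(V)$. Let $H'$ be the quotient by the subrepresentation they generate. Suppose that $H'\neq0$, and take the smallest $i$ whose summand has non-zero image in $H'$. The stabilizer of the line $\CC\ell$ in $\GL(V)$ preserves the increasing filtration by $i$. So we get a non-zero map
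\[
D_i\otimes(\CC\ell)^{\otimes t(j'-i-1)}\longrightarrow H'\otimes\big(\wpow{j'-i}(R_r)_{d-t}\big)^\vee
\]
which is equivariant for this stabilizer. Here $j'=j$ in \eqref{surj1} and $j'=j+1$ in \eqref{surj0}. The target is a representation of $\GL(V)$. Therefore the image contains a highest weight vector, and in its weight the exponent of $\ell$ is the largest one.

In any weight of $D_i$, each of $\ell_r,\dots,\ell_k$ has exponent $O(i+1)$. So our highest weight has $\ell$-exponent at most $t(j+2)$, and total degree at least $id-O(i+1)$. Hence $id\leq(n+1)t(j+2)+O(i+1)$, which proves the claim. For $r=0$ and $d\gg0$, the claim says that the summand $i=0$ suffices.

We now compose these surjections and their translates under the groups $\GL(V)$. At each stage we lift forms from $R_r$ to $S$ by means of the basis of $R_r$ over $\operatorname{Sym}V$ consisting of monomials in $\ell_{r+1},\dots,\ell_k$. The factors taken from $W$ at stage $r$ form the block $B_r$. By (S2), the resulting classes have the form \eqref{class}.
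\end{proof}

\subsection{Changing the centre}

Given positive integers $j_0,\dots,j_k$, we put
\[
J=\sum_r t_rj_r\qquad\text{and}\qquad \fc_r=\big(x_0^{t_0j_0},\dots,x_{r-1}^{t_{r-1}j_{r-1}}\big)\quad(0\leq r\leq k+1),
\]
so that $\fc_0=0$.

\begin{lemma}\label{centre}
Assume that $x_0,\dots,x_{r-1},\ell_r,\dots,\ell_k$ are linearly independent for every $r$. Assume that for each $r$, all $w_i$ with $i\in B_r$ lie in $\fc_{r+1}$, and all but at most $j_r$ of them lie in $\fc_r$. Then \eqref{class} is a sum of classes $(\bigotimes G_iw_i)\cdot\eta$, where $\eta\in A_{\leq J}$ and $G_i\in\{\ell_r^{t_r},x_r^{t_r}\}$ for $i\in B_r$.
\end{lemma}

\begin{proof}
For $r=0,\dots,k$ in turn we replace the denominator $\ell_r^{t_r}$ by $x_r^{t_rj_r}$. At step $r$ the other denominators generate $\fc_r+(\ell_{r+1}^{t_{r+1}},\dots,\ell_k^{t_k})$. This ideal contains all factors outside a set $I\subseteq B_r$ of size at most $j_r$. Apply Lemma~\ref{exchange} with $F=F_0=\ell_r^{t_r}$ and $L=x_r^{t_r}$. The term $I'=I$ is our class. In all other terms $F_0$ cancels from the denominator, which can then be raised to $L^{j_r}$.
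\end{proof}

\section{Vanishing near a linear space}\label{sec:vanishing}

We call a form $z^\tau G(x)\in S_d$ \emph{pure}, of \emph{height} $\deg G$ and \emph{depth} $|\tau|$. We say that it \emph{occupies} $y\in\PP^k$ if $G(y)\neq0$. Otherwise it vanishes on $\Lambda_y$. A tensor product of pure forms is also called pure, and we order its factors so that their heights satisfy $s_1\leq\dots\leq s_u$. All points $y$ in this section are taken from a fixed general set.

\begin{proposition}\label{vanishing}
There is an $\varepsilon\in(0,\frac12)$, depending only on $k$ and $\beta$, with the following property. For every $J$ there is a $K$ such that, if $d\gg0$ and $u\leq N(d)-N(\beta)$, then $\theta\cdot A_{\leq J}=0$ for every pure tensor $\theta$ satisfying:
\begin{itemize}
\item[(a)] at most $\varepsilon N(d)$ factors have depth greater than $\varepsilon d$;
\item[(b)] $N(s_i)\geq K+i$ whenever $s_i<d/2$.
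\end{itemize}
\end{proposition}

We begin with two easy lemmas.

\begin{lemma}\label{clear}
Consider pure forms of heights $s_1\leq\dots\leq s_m$ with $N(s_i)\geq K+i$ for all $i$, and a set $\Omega$ of $K+m$ points. Then their tensor product is a sum of pure tensors with the same heights, each of which leaves $K$ points of $\Omega$ unoccupied. In particular, if a pure tensor $\theta$ satisfies $N(s_i)\geq N(\beta)+i$ for all $i$, then $\theta\cdot A_{\leq0}=0$.
\end{lemma}

\begin{proof}
By Lagrange interpolation, the last form is a sum of pure forms of the same height which occupy at most one point of $\Omega$ each. Remove that point and use induction on $m$. For the last claim, the classes $e_y$ at $N(\beta)$ unoccupied points span $A_{\leq 0}$, and (S1) applies to each of them.
\end{proof}

\begin{lemma}\label{shift}
Suppose that $z^\tau G$ is the only factor of $\theta$ that occupies $y$. Let $\theta'$ be obtained by replacing it with $z^{\tau+\gamma}G'$, where $\deg G'=\deg G-|\gamma|$ and $G'(y)=G(y)$. Then $\theta\cdot\zeta^\gamma e_y=\theta'\cdot e_y$.
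\end{lemma}

\begin{proof}
The section $z^\gamma\delta\theta-x_0^{|\gamma|}\delta\theta'$ vanishes on $\Lambda_y$, so (S1) applies.
\end{proof}

The idea is now to move depth from one factor to another, until so many factors have depth zero that Lemma~\ref{clear} applies.

\begin{proof}[Proof of Proposition~\ref{vanishing}]
Write $N=N(d)$ and put
\[
K_0=N(\beta)+N(\beta+1),\quad K=K_0+N(\beta+J),\quad \kappa=\frac{2^{-k}}{15K_0},\quad \varepsilon=\frac\kappa k .
\]
Call a factor \emph{flat} if its depth is $0$, and \emph{deep} if its depth exceeds $\varepsilon d$. Since $N(s)\geq(s/d)^kN$ for $s\leq d$, a factor that is not deep satisfies $N(s_i)\geq(1-\kappa)N$.

Call a pure tensor with $\phi$ flat factors \emph{tame} if it satisfies (b) and has at most $2\kappa N+K_0\min(\phi,\kappa N+1)$ deep factors. For $d\gg0$ this bound is at most $2^{-k}N/5$. As $N(s)\geq2^{-k}N$ for $s\geq d/2$, it follows that
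\begin{equation}\label{deep}
N(s_i)\geq K+i\quad\text{for all deep factors of a tame tensor.}
\end{equation}

\emph{Step 1: separating the factors.} We claim that a tame tensor is a sum of pure tensors with the same heights, each of which admits a set $\Omega$ of $K$ points such that:
\begin{itemize}
\item every point of $\Omega$ is occupied by at most one factor, and every factor occupies at most one point of $\Omega$;
\item the factors occupying $\Omega$ are not deep, and if $\phi<\kappa N$ then they are not flat.
\end{itemize}
Start with $\lceil(1-\kappa)N\rceil$ points. By interpolation we may assume that each non-deep factor occupies at most one of them. Discard the points occupied by two or more non-deep factors, of which there are at most $N/2$. If $\phi<\kappa N$, also discard those occupied by a flat factor. At least $(\frac12-2\kappa)N\geq K+N/5$ points remain. Now apply Lemma~\ref{clear} to the deep factors, using \eqref{deep}.

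\emph{Step 2: reduction to $A_{\leq0}$.} The given $\theta$ is tame, so we may assume that it has a set $\Omega$ as in Step 1. Then $A_{\leq J}$ is spanned by the $\zeta^\gamma e_y$ with $y\in\Omega$ and $|\gamma|\leq J$. By (S1) and Lemma~\ref{shift}, each $\theta\cdot\zeta^\gamma e_y$ is zero or equals $\theta'\cdot e_y$. Here $\theta'$ differs from $\theta$ in one factor, of depth at most $\varepsilon d+J$, so it is tame. It therefore suffices to show that $\theta\cdot A_{\leq0}=0$ for all tame $\theta$. We use descending induction on $\phi$.

\emph{Step 3: the case $\phi\geq\kappa N$.} We check that $N(s_i)\geq N(\beta)+i$ for all $i$. For deep factors this follows from \eqref{deep}. For flat factors it is the hypothesis $u\leq N-N(\beta)$. For the others we have $i\leq u-\phi\leq(1-\kappa)N-N(\beta)$. So Lemma~\ref{clear} applies.

\emph{Step 4: the case $\phi<\kappa N$.} Take $\Omega$ as in Step 1, and disjoint subsets $D,D'\subseteq\Omega$ of sizes $N(\beta)$ and $N(\beta+1)$. Any $\eta\in A_{\leq0}$ is a combination of the $e_y$ with $y\in D$. If $y$ is unoccupied then $\theta\cdot e_y=0$. Otherwise the factor occupying $y$ is divisible by some $z_l$. Lemma~\ref{shift} then gives $\theta\cdot e_y=\theta'\cdot\zeta_le_y$, where in $\theta'$ the depth of this factor has dropped by one. Next, $\zeta_le_y$ is a combination of the $\zeta_le_{y'}$ with $y'\in D'$. Each $\theta'\cdot\zeta_le_{y'}$ is zero or equals $\theta''\cdot e_{y'}$, where in $\theta''$ the depth of the factor occupying $y'$ has risen by one. In both replacements we choose the new factor so that it occupies no other point of $\Omega$.

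Thus $\theta\cdot\eta$ is a sum of classes of the same kind, in which one unit of depth has passed from $D$ to $D'$. We repeat this in each term until a factor occupying a point of $D$ has become flat. Only the factors occupying $D\cup D'$ are changed. There are at most $K_0$ of them, and their total depth stays at most $K_0\varepsilon d\leq d/2$. So the resulting tensors are tame and have $\phi+1$ flat factors, which completes the induction.
\end{proof}

\section{The limit configuration of a sequence of classes}\label{sec:limit}

From now on we assume that Theorem~\ref{dual} fails for an infinite sequence of degrees $d$. For each of them choose $u\leq N(d)-N(\beta)$, a non-zero class \eqref{class}, and a linear form on $\HH(\wpow{u-1}M(d-\beta-k-1))$ that does not vanish on it. Letting the $w_i$ vary, we obtain a non-zero linear form
\[
\Phi\colon\ \bigotimes_{r=0}^k\bigotimes_{i\in B_r}S_{d-t_r}\longrightarrow\CC ,
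\]
which is alternating in each block. We may assume that $|B_k|$ is constant or tends to infinity.

We give each $S_d$ the $U(n+1)$-invariant inner product in which $x_0^d$ has norm one, and we scale $\Phi$ to have norm one. For $g\in U(n+1)$ let $\Phi_g=\Phi\circ g^{-1}$, which we also view as a unit vector. It arises in the same way as $\Phi$, from the linear forms $g\ell_r$. For almost all $g$ these satisfy the first assumption of Lemma~\ref{centre}.

Our goal in this section and the next is the following statement.

\begin{proposition}\label{concentration}
Choose $g$ according to Haar measure, and then a normalized tensor product of monomials $w=\bigotimes w_i$ with probability $|\Phi_g(w)|^2$. After passing to a subsequence of degrees, there is a $c>0$ with the following property. For every $\nu>0$ and all $d\gg0$, with probability at least $c$, at most $\nu N(d)$ of the $w_i$ have degree greater than $\varepsilon d/2$ in $z$.
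\end{proposition}

\subsection{Operators}

For an operator $B$ on the tensor product, put $\omega(B)=\int\langle B\Phi_g,\Phi_g\rangle\,dg$. If $C$ acts on a single factor $S_{d'}$, then $\omega(C\otimes1)=\tr C/\dim S_{d'}$ by Schur's lemma. Decomposing $C$ into operators of rank one and using Cauchy--Schwarz, we get
\begin{equation}\label{onebody}
|\omega(C\otimes B)|\leq\|C\|_1\,\|B\|\,/\dim S_{d'}
\end{equation}
for every $B$ acting on the other factors. Here $\|\cdot\|_1$ is the trace norm.

When dealing with the block $B_r$, we write $C\equiv C'$ if $\|C-C'\|_1=o(d^{n-r})$. Since $|B_r|=O(d^r)$, replacing one factor at a time in \eqref{onebody} gives
\begin{equation}\label{replace}
\omega\Big(\bigotimes_rC_r^{\otimes B_r}\Big)-\omega\Big(\bigotimes_rC_r'^{\,\otimes B_r}\Big)\to0\qquad\text{if $C_r\equiv C_r'$ all have norm $\leq1$.}
\end{equation}

We recall some standard properties of Berezin--Toeplitz operators \cite{BMS}. For $p\in\PP^n$, let $E_p$ be the orthogonal projection of $S_d$ onto the orthogonal complement of the forms vanishing at $p$. For a continuous function $\psi$ put $T_\psi=\dim S_d\int\psi(p)E_p\,dp$. Here and below, invariant measures have total mass one. Then $T_1=1$, and $T_\psi\geq0$ if $\psi\geq0$. Let $m_F$ denote multiplication by a form $F$. As $d\to\infty$, the operators
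\[
T_\psi T_{\psi'}-T_{\psi\psi'},\qquad T_\psi E_p-\psi(p)E_p,\qquad m_Fm_{F'}^*-T_{F\overline{F'}}
\]
tend to zero in norm, the second one uniformly in $p$. In the third, $F$ and $F'$ have equal degrees and are evaluated on unit vectors.

For a linear space $\Lambda$ with ideal $I_\Lambda$, let $\Pi_{\Lambda,e}$ be the projection onto the orthogonal complement of $I_\Lambda^e$. In unitary coordinates adapted to $\Lambda$, its image is spanned by the monomials of degree less than $e$ in the equations of $\Lambda$. So its rank is $O(d^{\dim\Lambda})$, and its commutators with $m_F$, $m_F^*$ and $T_\psi$ tend to zero in norm. Moreover $\|T_\psi\Pi_{\Lambda,e}\|\to0$ if $\psi$ vanishes on $\Lambda$. By invariance under the unitary group of $\Lambda$ it follows that
\begin{equation}\label{szego}
d^{-\dim\Lambda}\tr(\Pi_{\Lambda,e}T_\psi)\to\text{const}\cdot\int_\Lambda\psi,\qquad\qquad \Pi_{\Lambda,1}=\rk\Pi_{\Lambda,1}\int_\Lambda E_p\,dp .
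\end{equation}

\subsection{A random configuration}

For $m=1,2,\dots$ choose linear forms $\xi^m_0,\dots,\xi^m_{k-1}$ with independent standard complex Gaussian coefficients, and write $\xi$ for the whole collection. We consider the following linear spaces of codimension $k$:
\begin{itemize}
\item the space $V(x_0,\dots,x_{k-1})$;
\item the fibres $\Lambda_y$, for $y$ in a fixed infinite sequence of points with algebraically independent coordinates;
\item the spaces $\Lambda^m_j=V(\xi^m_0,\dots,\xi^m_{j-1},x_{j+1},\dots,x_k)$, for $0\leq j\leq k$.
\end{itemize}
The spaces $\Lambda^m:=\Lambda^m_k$ are independent and uniformly distributed. We call them the \emph{test spaces}.

Number all pairs $(\Lambda,e)$, with $\Lambda$ in this list and $e\geq1$, by $a=1,2,\dots$. We do this so that $e$ increases for each $\Lambda$, so that the numbers $a_m$ of the pairs $(\Lambda^m,1)$ increase with $m$, and so that no pair before the $a_m$th involves $\xi^m$. Let $\fa_{k,a}$ be the intersection of the ideals $I_\Lambda^e$ over the first $a$ pairs. Put
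\[
\fa_{r,a}=\fa_{k,a}\cap(x_0,\dots,x_{r-1})^a\quad(r<k,\ a\geq1),\qquad\fa_{r,0}=S .
\]
Let $\Pi_{r,a}$ be the projection onto the orthogonal complement of $\fa_{r,a}$, and let $Q_{r,a}=\Pi_{r,a}-\Pi_{r,a-1}$. We omit $r$ when it is clear from the factor on which these operators act.

\begin{lemma}\label{projectors}
We have $Q_{r,a}\equiv\Pi_{\Lambda,e}-\Pi_{\Lambda,e-1}$. Here $(\Lambda,e)$ is the $a$th pair if $r=k$, and $(\Lambda,e)=(V(x_0,\dots,x_{r-1}),a)$ if $r<k$.
\end{lemma}

\begin{proof}
For $r<k$, the difference $\Pi_{r,a}-\Pi_{\Lambda,a}$ is a projection of rank $O(d^{n-k})$. Now let $r=k$, and let $\Lambda\neq\Lambda'$ be in the list. Write $1=T_\psi+T_{1-\psi}$, where $\psi$ vanishes on $\Lambda$ and equals $1$ on all but an arbitrarily small part of $\Lambda'$. Then \eqref{szego} gives $\tr(\Pi_{\Lambda,e}\Pi_{\Lambda',e'})=o(d^{n-k})$.

Let $\Sigma$ be the sum of the $\Pi_{\Lambda,e}$, over the spaces $\Lambda$ occurring in the first $a$ pairs, each taken with its largest exponent. Every summand is at most $\Pi_a$, and $\rk\Pi_a\leq\tr\Sigma$. Hence
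\[
\tr(\Pi_a-\Sigma)^2=\rk\Pi_a-\tr\Sigma+o(d^{n-k})\leq o(d^{n-k}).
\]
As $\Pi_a-\Sigma$ has rank $O(d^{n-k})$, this gives $\Pi_a\equiv\Sigma$, and the lemma follows.
\end{proof}

Let $a(d)\to\infty$ so slowly that $\rk\Pi_{k,a(d)}=o(d^n)$, and put $Q_\infty=1-\Pi_{a(d)}$. Given $\xi$, we assign to each index $i\in\{1,\dots,u\}$ a random \emph{label} in $\{1,\dots,a(d),\infty\}$ and a random point $p_i\in\PP^n$. Their joint law is defined by
\[
\EE\Big[\prod_i\mathbf 1(\text{$i$ has label $a(i)$})\,\psi_i(p_i)\Big]=\omega\Big(\bigotimes_iQ_{a(i)}T_{\psi_i}Q_{a(i)}\Big).
\]
This is a probability law, and it is symmetric within each block. Let $\Gamma_{r,a}$ be the multiset of points of the indices in $B_r$ with label $a$. Let $\tilde p_1,\tilde p_2,\dots$ be the points of the first, second, \dots\ index of $B_k$, continued by independent uniform points once $B_k$ is exhausted.

The expected size of $\Gamma_{r,a}$ is $|B_r|\rk Q_{r,a}/\dim S_{d-t_r}$, which is bounded uniformly in $d$ and $\xi$. So the laws $\mu_{d,\xi}$ of the configuration $((\Gamma_{r,a}),(\tilde p_j))$ are tight. Pass to a subsequence along which the functions $\xi\mapsto\int\Psi\,d\mu_{d,\xi}$ converge weakly in $L^2$, for all $\Psi$ in a countable convergence-determining family. By Mazur's lemma, suitable convex combinations of tails of this sequence converge weakly to a probability law $\mu_\xi$, for almost every $\xi$.

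This defines the \emph{limit configuration}, jointly with $\xi$. Expectations of bounded continuous functions of $\xi$ and the configuration converge. Moreover, for almost every $\xi$ we have
\begin{equation}\label{fatou}
\int\Psi\,d\mu_\xi\leq\limsup_d\int\Psi\,d\mu_{d,\xi}\qquad\text{for all continuous $\Psi\geq0$.}
\end{equation}
From now on $\Gamma_{r,a}$ and $\tilde p_j$ refer to the limit. The points of the sets $\Gamma_{r,a}$ are called the \emph{labelled points}.

\subsection{Three properties}

\begin{lemma}\label{avoid}
Almost surely, the points of $\Gamma_{r,a}$ lie on the space $\Lambda$ of Lemma~\ref{projectors}, and they avoid any prescribed proper linear subspace of $\Lambda$, which may depend on $\xi$. If the $a$th pair has exponent $1$, then $\EE|\Gamma_{k,a}|\leq\binom nk$.
\end{lemma}

\begin{proof}
By Lemma~\ref{projectors}, \eqref{szego} and \eqref{fatou}, the intensity measure of $\Gamma_{r,a}$ given $\xi$ is at most a multiple of the invariant measure on $\Lambda$. For exponent $1$ its mass is at most
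\begin{equation}\label{mass}
\lim_{d\to\infty}N(d)\binom{d+n-k}{n-k}\Big/\binom{d+n}{n}=\binom nk .
\end{equation}
This proves both claims.
\end{proof}

A \emph{pattern of level $a$} is a finite set $I$, in which each element $i$ carries a block number $r(i)$ and a label $a(i)\leq a$. For instance, the labelled points with label at most $a$ form such a pattern. Consider a tensor product of forms $v_i$ whose factors are divided into blocks, and identify $I$ with a set of factors in the prescribed blocks. We call the tensor \emph{admissible} if $v_i\in\fa_{r(i),a(i)-1}$ for $i\in I$, while all other factors of the $r$th block lie in $\fa_{r,a}$.

Let $P$ be a multihomogeneous polynomial in variables $\mathbf y_i$, $i\in I$. It acts on tensors by multiplication. We say that $P$ \emph{kills} $\Phi$ if, for all large $d$ and almost all $g$, we have $\Phi_g(Pw)=0$ for every admissible $w$ of the appropriate degrees.

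\begin{lemma}\label{support}
Almost surely the following holds for all $a$. If $P$ kills $\Phi$, for the pattern formed by the points $(p_i)_{i\in I}$ with label at most $a$, then $P((p_i)_{i\in I})=0$.
\end{lemma}

\begin{proof}
Fix $\xi$. There are countably many patterns and multidegrees, and for each of them the polynomials that kill $\Phi$ form a finite-dimensional space. So we may fix the pattern and the polynomial $P=\sum_\alpha\bigotimes_{i\in I}F_{\alpha,i}$.

The adjoint $m_F^*$ is a differential operator of order $\deg F$. So there is an $a'>a$ such that all the $m_{F_{\alpha,i}}$ map the image of $\Pi_a$ into that of $\Pi_{a'}$. Put $R=1-\frac12\Pi_a-\frac12\Pi_{a'}$. For a pair $\alpha,\alpha'$ put
\[
C_i=m_{F_{\alpha,i}}(1-\Pi_{a(i)-1})\,m_{F_{\alpha',i}}^*Q_{a(i)},\qquad C_i'=Q_{a(i)}T_{F_{\alpha,i}\overline{F_{\alpha',i}}}\,Q_{a(i)} .
\]
By Lemma~\ref{projectors} we have $C_i\equiv C_i'$. Both operators live on the image of $\Pi_{a'}$, where $R$ has norm at most $\frac12$. Consider the polynomial
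\[
\omega\Big(\bigotimes_r\big(R+\textstyle\sum_{r(i)=r}\tau_iC_i\big)^{\otimes B_r}\Big)
\]
in the variables $\tau_i$. For $\tau$ in a small fixed polydisc, all factors have norm at most $1$. By \eqref{replace} and Cauchy's estimates, the coefficient of $\prod_{i\in I}\tau_i$ therefore changes by $o(1)$ when the $C_i$ are replaced by the $C_i'$.

Now sum this coefficient over $\alpha,\alpha'$. With the $C_i$, we get a sum of terms $\omega(B)$, where the image of $B$ is contained in $P$ times the span of the admissible tensors. So the sum is zero. With the $C_i'$, we get $\int\Psi\,d\mu_{d,\xi}$. Here $\Psi$ is zero unless the points with label at most $a$ have the given pattern. In that case $\Psi$ is the sum of $|P|^2$ over all ways of matching these points with $I$, multiplied by $\frac12$ for each point with label in $(a,a']$. By \eqref{fatou}, $\Psi$ vanishes almost surely in the limit.
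\end{proof}

Write $\Gamma^m=\Gamma_{k,a_m}\subseteq\Lambda^m$. Let $\mathcal F_m$ be the $\sigma$-algebra generated by $\xi^1,\dots,\xi^m$ and $\Gamma^1,\dots,\Gamma^m$. Let $\rho$ be the conditional law of $\tilde p_1$ given all the $\mathcal F_m$, which is a random probability measure on $\PP^n$. For a continuous function $\psi(p,\Lambda)$ of a point and a linear space of codimension $k$, let $\bar\psi(p)$ be its average over the spaces $\Lambda$ through $p$.

\begin{lemma}\label{lln}
Let $\psi\geq0$ be continuous and let $L>0$. Almost surely
\[
\limsup_{m\to\infty}\frac1m\sum_{j=1}^m\min\Big(L,\sum_{p\in\Gamma^j}\psi(p,\Lambda^j)\Big)\leq\binom nk\int\bar\psi\,d\rho .
\]
\end{lemma}

\begin{proof}
Let $\Psi\geq0$ be a bounded continuous function of the data generating $\mathcal F_{m-1}$. In degree $d$, symmetry in $B_k$ gives
\[
\EE\Big[\Psi\sum_{p\in\Gamma^m}\psi(p,\Lambda^m)\Big]=|B_k|\ \EE_\xi\ \omega\big(Q_{a_m}T_{\psi(\cdot,\Lambda^m)}Q_{a_m}\otimes B\big).
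\]
Here $B$ is the bounded operator that represents $\Psi$ on the remaining factors. By our choice of numbering, it does not depend on $\xi^m$. By Lemma~\ref{projectors} and \eqref{szego},
\[
Q_{a_m}T_{\psi(\cdot,\Lambda^m)}Q_{a_m}\equiv\rk\Pi_{\Lambda^m,1}\int_{\Lambda^m}\psi(p,\Lambda^m)E_p\,dp .
\]
The average of the right-hand side over $\xi^m$ is $(\rk\Pi_{\Lambda^m,1}/\dim S_{d-t_k})\,T_{\bar\psi}$. Furthermore $\EE_\xi\,\omega(T_{\bar\psi}\otimes B)=\EE[\Psi\,\bar\psi(\tilde p_1)]+o(1)$, because $\rk\Pi_{k,a(d)}=o(d^n)$. Using \eqref{onebody}, \eqref{mass} and $|B_k|\leq N(d)$, we obtain in the limit
\[
\EE\Big[\sum_{p\in\Gamma^m}\psi(p,\Lambda^m)\ \Big|\ \mathcal F_{m-1}\Big]\leq\binom nk\,\EE\big[\bar\psi(\tilde p_1)\mid\mathcal F_{m-1}\big].
\]
By martingale convergence the right-hand side tends to $\binom nk\int\bar\psi\,d\rho$. The lemma now follows from the strong law of large numbers for bounded martingale differences.
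\end{proof}

\section{Finding the linear space}\label{sec:plane}

\subsection{The labelled points trace out a variety}

The next result is algebraic. Studying syzygies through modules on Cartesian powers of the variety is in the spirit of \cite{ELY}, and recovering a variety from moments along linear sections is familiar from the converse of Abel's theorem \cite{Griffiths}.

\begin{proposition}\label{variety}
Almost surely there is a non-empty closed subset $Y\subseteq\PP^n$ of pure dimension $k$ such that $Y\cap\Lambda^m\subseteq\Gamma^m$ for all but finitely many $m$.
\end{proposition}

\begin{proof}
Fix a typical outcome, with labelled points $p_i$ and corresponding variables $\mathbf y_i$. Let $\mathcal R$ be the ring of fractions $P/P'$, where $P,P'$ are multihomogeneous of the same multidegree in finitely many $\mathbf y_i$, and $P'$ does not vanish at $(p_i)$. This is a local ring with residue field $\CC$.

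Call an element of $\mathcal R\otimes\mathbf A$ \emph{null} if it can be written as $\sum_\alpha(P_\alpha/P')\otimes\eta_\alpha$ in such a way that, for some $a$,
\[
\sum_\alpha(P_\alpha\theta)\cdot\eta_\alpha=0
\]
for every $\theta$ that is admissible for the pattern of the points with label at most $a$. Here the number of factors and the common degree of the factors of $P_\alpha\theta$ are arbitrary, and all variables that occur have label at most $a$. Tensors that are admissible at a higher level are admissible at level $a$. It follows that the null elements form a submodule.

Lemma~\ref{exchange} provides null elements, as follows. Let $\eta=[h;F_0,\dots,F_k]$, let the $a$th pair be $(\Lambda,e)$, and suppose that $I_\Lambda^e\subseteq(F_1,\dots,F_k)$. Let $I$ be the set of $i$ with label at most $a$ and $p_i\in\Lambda$. If $f=F/L$, where $L$ vanishes neither on all of $\Lambda$ nor at any of these points, then
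\begin{equation}\label{null}
\prod_{i\in I}\big(f-f(\mathbf y_i)\big)\,\eta\quad\text{is null.}
\end{equation}
Indeed, each other factor with label at most $a$ can first be multiplied by a form in $I_\Lambda^e$ that does not vanish at its point. All remaining factors lie in $I_\Lambda^e$ by admissibility.

Let $\mathcal M$ be the image of $\mathcal R\otimes A$ in the quotient of $\mathcal R\otimes\mathbf A$ by the null elements.

\emph{Step 1: $\mathcal M\neq0$.} For $r=0,\dots,k$ in turn, choose $a'_r$ with $\fa_{r,a'_r}\subseteq\fc_r$. Then choose $j_r$ larger than the number of points of the $r$th block with label at most $a'_r$. By Lemma~\ref{avoid}, for each of these points there is a form in $\fc_{r+1}$ that does not vanish there. Let $P_0$ be the tensor product of all these forms. If $w$ is admissible of high level, then Lemma~\ref{centre} applies to $P_0w$.

Suppose that $\mathcal M=0$. Since $A_{\leq J}$ is finite-dimensional, there is then a $P_1$, not vanishing at $(p_i)$, such that $(P_1\theta)\cdot A_{\leq J}=0$ for all admissible $\theta$ of high level. Admissibility is preserved under multiplication by the forms $G_i$ of Lemma~\ref{centre}. So $P_0P_1$ kills $\Phi$, which contradicts Lemma~\ref{support}.

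\emph{Step 2: $\mathcal M$ is finitely generated.} Let $a$ be the number of a pair $(\Lambda_y,1)$. By Lemma~\ref{avoid}, the points on $\Lambda_y$ with label at most $a$ are those of $\Gamma_{k,a}$, and their expected number is at most $\binom nk$. By Fatou's lemma there are almost surely a $j\geq1$ and infinitely many $y$ for which this number is at most $j$. Call these $y$ \emph{good}.

Apply \eqref{null} with $f=\zeta_l$. If $y$ is good and $\gamma_l\geq j$, it expresses $\zeta^\gamma e_y$ in $\mathcal M$ in terms of classes with smaller $\gamma_l$. The classes $\zeta^\gamma e_y$ with $y$ good span $A$. Hence $\mathcal M$ is generated by $A_{\leq(n-k)j}$. By Nakayama's lemma there is a non-zero $\mathcal R$-linear map $\lambda\colon\mathcal M\to\CC$.

\emph{Step 3: construction of $Y$.} The restriction of $\lambda$ to $A$ is a family of forms $\lambda_\gamma\in\CC[x]_{\beta+|\gamma|}$, with $\lambda(\zeta^\gamma e_y)=\lambda_\gamma(y)$. It is an element of the graded dual of the $S$-module $\bigoplus_sH^k(\PP^n\setminus O,\OO(s))$. On such families $(\mu_\gamma)$, the variables $x$ act by multiplication, and $z_l$ acts by shifting the index $\gamma_l$.

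By \eqref{null}, for every $\mu\in S\lambda$ and every good $y$, the values $\mu_\gamma(y)$ satisfy a monic recurrence of order at most $j$ in each $\gamma_l$. The good points are Zariski dense. So $\mu$ is determined by its components with all $\gamma_l<j$, and $S\lambda$ embeds in a free $\CC[x]$-module of finite rank. Write $S\lambda=S/\mathfrak b$. Then $Y=\operatorname{Proj}S/\mathfrak b$ is non-empty, has pure dimension $k$, and is disjoint from $O$.

The functor $H^k(\PP^n\setminus O,\cdot)$ is right exact. Hence there is a linear form $\bar\lambda$ on $H^k(Y,\OO(-\beta-k-1))$ such that
\begin{equation}\label{restrict}
\lambda(\eta)=\bar\lambda(\eta|_Y)
\end{equation}
for all $\eta\in A$. By duality, $\bar\lambda$ is a section of $\omega_Y(\beta+k+1)$ with annihilator $\mathfrak b$. So it defines an injection $\OO_Y\to\omega_Y(\beta+k+1)$.

\emph{Step 4: moving to a test space.} Almost surely, every non-zero polynomial vanishes at only finitely many of the $\xi^m$. So for all but finitely many $m$, the forms $\xi_j=\xi^m_j$ are general with respect to $Y$ and $\bar\lambda$. Fix such an $m$, and for $0\leq j\leq k$ put
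\[
O_j=V(\xi_0,\dots,\xi_{j-1},x_j,\dots,x_k),\qquad A_j=H^k(\PP^n\setminus O_j,\OO(-\beta-k-1)).
\]
The spaces $O_j$ miss $Y$, and by Lemma~\ref{avoid} they contain no labelled point. We show by induction on $j$ that $A_j$ maps into $\mathcal M$, and that \eqref{restrict} holds on $A_j$. For $j=0$ this is Step 3.

The space $\Lambda^m_j$ contains both $O_j$ and $O_{j+1}$ as hyperplanes. An element of $A_{j+1}$ can be written as $\eta=[h;\xi_j^e,F_1,\dots,F_k]$, where $F_1,\dots,F_k$ are powers of the equations of $\Lambda^m_j$. Put $f=(\xi_j/x_j)^e$, so that $f^s\eta\in A_j$ for all $s\geq1$. The elements $f(\mathbf y_i)$ in \eqref{null} are units of $\mathcal R$. Hence $\eta$ maps into $\mathcal M$. Moreover there is a polynomial $\chi_1$ with $\chi_1(0)=1$ such that $\lambda(\chi_1(f)f^s\eta)=0$ for all $s\geq0$.

The scheme $Y\cap V(F_1,\dots,F_k)$ is finite, and $f$ is a unit on it. So $\chi_2(f)$ vanishes on this scheme, for some polynomial $\chi_2$ with $\chi_2(0)=1$. Put $\eta'=\chi_1(f)\chi_2(f)\eta$. Then $\lambda(\eta')=0$, and $\eta'|_Y=0$ by the argument for (S1). Since $\eta-\eta'\in A_j$, equation \eqref{restrict} holds for $\eta$.

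\emph{Step 5: comparing supports.} Consider the linear form
\[
f\longmapsto\lambda\big(f\,[1;x_k^{\beta+1},\xi_0,\dots,\xi_{k-1}]\big)
\]
on the coordinate ring of the affine space $\Lambda^m\setminus O_k$. By \eqref{null} and Lemma~\ref{avoid}, it is annihilated by $\prod_{p\in\Gamma^m}(f'-f'(p))$ for every affine-linear function $f'$. So its support is contained in $\Gamma^m$.

By Step 4, it is up to sign the image of $\bar\lambda$ in $\omega_Y(\beta+k+1)\otimes\OO_{\Lambda^m}\cong\omega_{Y\cap\Lambda^m}$. Here we use that the general space $\Lambda^m$ meets $Y$ in finitely many Cohen--Macaulay points. The injection of Step 3 stays injective on a general linear section. So the support is all of $Y\cap\Lambda^m$.
\end{proof}

\subsection{A volume count}

We use the Crofton formula in complex projective space, a case of the general kinematic formula in \cite{Howard}. Let $Y$ be a reduced variety of pure dimension $k$. Let $\vol_Y$ be its Fubini--Study volume measure, normalized to have total mass $\deg Y$. Then
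\begin{equation}\label{crofton}
\int\sum_{p\in Y\cap\Lambda}\psi(p,\Lambda)\,d\Lambda=\binom nk\int_Y\int_{\Lambda\ni p}\psi(p,\Lambda)\,\alpha(p,\Lambda)\,d\Lambda\,d\!\vol_Y(p).
\end{equation}
Here $\alpha(p,\Lambda)$ is the squared absolute value of the determinant of the orthogonal projection $T_pY\to(T_p\Lambda)^\perp$. The constant can be checked by taking $\psi=1$, since the mean of $\alpha$ is $\binom nk^{-1}$. It is the same constant as in Lemma~\ref{lln}, and this makes the argument sharp.

\begin{proof}[Proof of Proposition~\ref{concentration}]
By Proposition~\ref{variety} the sets $\Gamma^m$ are not all empty, so $|B_k|\to\infty$. Let $Y$ be as in that proposition, with its reduced structure. Almost surely the test spaces are equidistributed, and Lemma~\ref{lln} holds for all integers $L$ and a countable dense set of functions $\psi\geq0$. The integrand on the left of \eqref{crofton} is bounded and continuous on an open set of full measure. Therefore
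\[
\int_Y\int_{\Lambda\ni p}\psi(p,\Lambda)\,\alpha(p,\Lambda)\,d\Lambda\,d\!\vol_Y(p)\leq\int\bar\psi\,d\rho
\]
for all continuous $\psi\geq0$.

Near a smooth point of $Y$, let $\psi$ concentrate on the spaces $\Lambda$ that are almost orthogonal to $Y$, where $\alpha$ is close to $1$. We find that $\vol_Y\leq\rho$. Since $\rho$ is a probability measure, $Y$ has degree one and $\rho=\vol_Y$. By symmetry, each $\tilde p_j$ has conditional law $\rho$. So almost surely all the points $\tilde p_j$ lie on one $k$-plane.

The law of $(\tilde p_1,\dots,\tilde p_m)$ is given by the limits of $\omega(T_{\psi_1}\otimes\dots\otimes T_{\psi_m}\otimes1)$, so it is $U(n+1)$-invariant. Let $2c>0$ be the probability that $|z|^2\leq\varepsilon/4$ on all unit vectors of a uniformly random $k$-plane. Let $\chi\colon[0,1]\to[0,1]$ be continuous, equal to $1$ on $[0,\varepsilon/4]$ and to $0$ on $[\varepsilon/2,1]$. Let $Z$ be the average of $\chi(\deg_z(w_i)/d)$ over $i\in B_k$. The diagonal operator $\chi(\deg_z/d)$ differs from $T_{\chi(|z|^2)}$ by $o(1)$ in norm. So for every $m$,
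\[
\lim_{d\to\infty}\EE[Z^m]=\EE\Big[\prod_{j=1}^m\chi\big(|z(\tilde p_j)|^2\big)\Big]\geq2c .
\]
We may assume that $\nu<1$. Choosing $m$ with $(1-\nu/2)^m<c$, we see that $Z\geq1-\nu/2$ with probability at least $c$ when $d\gg0$. The other blocks have only $O(d^{k-1})$ elements, so the proposition follows.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{dual}]
We keep the assumption made at the start of Section~\ref{sec:limit}, and derive a contradiction. Let $w=\bigotimes w_i$ and $c$ be as in Proposition~\ref{concentration}. By Schur's lemma, each $w_i$ is uniformly distributed among the monomials of its degree. As before, the height of a monomial is its degree in $x$. We impose three conditions on $w$.

(i) Once $j_0,\dots,j_{r-1}$ are fixed, the expected number of $i\in B_r$ with $w_i\notin\fc_r$ is bounded. Once $j_r$ is also fixed, the expected number with $w_i\notin\fc_{r+1}$ is $O(1/d)$. So by Markov's inequality we can choose $j_0,\dots,j_k$ such that, for $d\gg0$, the tensor $w$ satisfies the hypothesis of Lemma~\ref{centre} with probability at least $1-c/3$. This choice determines $J$, and hence the constant $K$ of Proposition~\ref{vanishing}.

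(ii) The expected number of $w_i$ of height at most $s$ is $O((s+1)^{k+1}/d)$. So with probability tending to one, no $w_i$ has a height $s$ with $N(s)<2K$. Now let $\sigma>0$, and apply Markov's inequality to dyadic ranges of $s$. It shows that, except with probability $O(\sigma)$, for every $s\leq\sigma d$ at most $N(s)/2$ of the $w_i$ have height at most $s$. Fix $\sigma$ so small that for $d\gg0$ both statements hold with probability at least $1-c/3$.

(iii) Put $\nu=\min(\varepsilon,\sigma^k/2)$. With probability at least $c$, at most $\nu N(d)$ of the $w_i$ have degree greater than $\varepsilon d/2$ in $z$.

For large $d$ the three conditions hold simultaneously with positive probability. So there is a $w$ satisfying them, and a $g$ to which Lemma~\ref{centre} applies, with $\Phi_g(w)\neq0$. Let $s_1\leq\dots\leq s_u$ be the heights of the $w_i$. If $s_i\leq\sigma d$, then $N(s_i)\geq K+i$ by (ii). If $\sigma d<s_i<d/2$, then (iii) gives $i\leq\nu N(d)\leq N(s_i)/2$, and again $N(s_i)\geq K+i$.

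By (i) and Lemma~\ref{centre}, the class \eqref{class} attached to $g$ and $w$ is a sum of classes $(\bigotimes G_iw_i)\cdot\eta$ with $\eta\in A_{\leq J}$. Expand the $G_i$ into monomials. Multiplying by such a monomial does not lower the height, and raises the degree in $z$ by at most $\max t_r$. So all the resulting pure tensors satisfy conditions (a) and (b) of Proposition~\ref{vanishing}. Hence the class is zero, which contradicts $\Phi_g(w)\neq0$.
\end{proof}

By Section~\ref{sec:koszul} we conclude that $K_{p,q}(n,b;d)=0$ for $p>p_{\max}$ and $d\gg0$. Together with the non-vanishing at $p=p_{\max}$ from \cite{EL,EEL}, this proves Theorem~\ref{main}.

\end{document}
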